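\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\allowdisplaybreaks

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\Ev}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand*{\pd}[2]{\frac{\partial#1}{\partial#2}}
\let\kappa\varkappa
\let\phi\varphi
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Integrable scalar evolution equations]{Hierarchies and
Hamiltonian operators of integrable scalar evolution equations}
\author{Claude}
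\date{Autonomous unpublished manuscript}

\begin{abstract}
  Scalar evolution equations with symmetries of arbitrarily high order
  are studied, the right-hand side being an arbitrary analytic
  function. We prove that such an equation either is related to a
  linear equation by a B\"acklund transformation or belongs to the
  hierarchy of an equation of order three or five. In the second case
  we construct infinitely many compatible weakly nonlocal Hamiltonian
  operators for it. No Hamiltonian structure, recursion operator, or
  Lax pair is assumed. The proofs rest on the analysis of resonances
  between formal solutions of the linearized equation.
\end{abstract}
\maketitle

\section*{Introduction}

We prove a structure theorem for the scalar evolution equations
\begin{equation}\label{eq:main}
  u_t=F(x,u,u_1,\dots,u_n),\qquad u_j=\partial^ju/\partial x^j,\quad n\ge2,
\end{equation}
that have time-independent symmetries of arbitrarily high order. Only
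analyticity is required of~$F$. Such an equation has a sequence of
canonical conservation laws. It is called \emph{S-integrable} if
infinitely many of them are independent, and \emph{C-integrable}
otherwise. The result is the following alternative.
\begin{itemize}
\item An S-integrable equation belongs to a commutative hierarchy that
  contains an equation of order $3$ or~$5$
  (Theorem~\ref{thm:orders}). It has infinitely many pairwise
  compatible weakly nonlocal Hamiltonian operators
  (Theorem~\ref{thm:ham}).
\item A C-integrable equation is related to a linear equation by a
  B\"acklund transformation (Theorem~\ref{thm:lin}).
\end{itemize}

Our starting point is the paper~\cite{KKV} by Kersten, Krasil'shchik,
and Verbovetsky. They look for Hamiltonian operators of an
equation~$\mathscr{E}$ among the solutions of
\begin{equation}\label{eq:kkv}
  \ell_{\mathscr{E}}\circ A+A\circ\ell^*_{\mathscr{E}}=0,
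\end{equation}
and in each of their examples they find nonlocal solutions whose tails
are made of symmetries. Theorem~\ref{thm:ham} shows that for a scalar
S-integrable equation such solutions always exist. For the KdV
equation the tails were computed in~\cite{EOR}. Maltsev and
Novikov~\cite{MN} called operators of this shape weakly nonlocal and
suggested that the higher Hamiltonian operators of integrable systems
are weakly nonlocal in general. Sergyeyev~\cite{Ser} proved this for
hierarchies that come with a suitable recursion operator.

That no new hierarchies start in order higher than five is an old
expectation of the symmetry approach, see~\cite[Section~2.1.2]{HS}; it
is still quoted as a conjecture in~\cite{CLP}. Sanders and Wang proved
it for homogeneous polynomial equations~\cite{SW} and for some
homogeneous nonpolynomial ones~\cite{SW2}. For general~$F$,
quasilinearity and polynomiality in the top three derivatives were
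obtained under conditions on conserved densities~\cite{Bil,MB}.
Linearizability was known for $n=2$ from Svinolupov's
list~\cite{Svi}.

Section~\ref{sec:gen} recalls formal recursion operators and the formal
solution of the linearized equation~\cite{IS,CLL}, which we treat as a
vector field (a pseudosymmetry in the sense of~\cite{Sok2}). In
Section~\ref{sec:var} we vary this solution along one and two others.
The resulting series have poles at common zeros of the polynomials
$\sum z_i^m-(\sum z_i)^m$. These polynomials, and the use of the
Skolem--Mahler--Lech theorem, come from~\cite{SW,BSW}; the role of
resonances goes back to~\cite{ZS}. We expand in frequencies at an
arbitrary jet rather than in powers of~$u$, and this is why $F$ may be
arbitrary. In Section~\ref{sec:res} the poles are shown to be simple.
Their residues yield the hierarchy (Section~\ref{sec:hier}), the
Hamiltonian operators (Section~\ref{sec:ham}), and the linearization
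(Section~\ref{sec:lin}). Section~\ref{sec:ex} contains two examples. In
the Appendix we show that the given symmetries need not be assumed to
commute.

\section{Generalities: Symmetries and formal recursion operators}
\label{sec:gen}

\subsection{Evolution equations}
We work locally and over~$\CC$. Fix an open disc for each of the
coordinates $x$, $u=u_0$, $u_1,\dots$ Let $\cA$ be the ring of
holomorphic functions of finitely many coordinates on the product of
these discs, and $\cF$ its field of fractions. For $f,G\in\cA$ put
\begin{equation*}
  D=\pd{}{x}+\sum_j u_{j+1}\pd{}{u_j},\qquad
  \Ev_G=\sum_j D^j(G)\pd{}{u_j},\qquad
  \ell_f=\sum_j\pd{f}{u_j}D^j,
\end{equation*}
and $\ord f=\ord\ell_f$. Integration by parts shows that every $f$ is
congruent modulo $D\cA$ to a function~$\rho$ such that either
$\ord\rho\le0$, or $\ord\rho=j\ge1$ and
$\partial^2\rho/\partial u_j^2\ne0$. It also shows that
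$\delta f/\delta u=0$ if and only if $f\in D\cA$.

Let $F\in\cA$ have order $n\ge2$. Shrinking the discs, we assume that
$\partial F/\partial u_n=a^n$ with $a$ invertible in~$\cA$. Functions
$G,K\in\cA$ \emph{commute} if $\Ev_G(K)=\Ev_K(G)$, and a
\emph{symmetry} is a function that commutes with~$F$. \emph{Throughout
the paper, \eqref{eq:main} has symmetries of arbitrarily high order.}

\subsection{The formal eigenfunction}
By a theorem of Ibragimov and Shabat (\cite{IS}; see
\cite[Theorem~4 and Proposition~2]{HS}), there is a pseudodifferential
operator $L=aD+\dots$ such that
\begin{equation}\label{eq:L}
  \Ev_F(L)=[\ell_F,L],
\end{equation}
and the solutions of~\eqref{eq:L} are exactly the elements of
$\CC((L^{-1}))$. The operator $L$ is a limit of series in roots of the
linearizations of symmetries, so its coefficients lie in~$\cA$.

Define an $\cA$-linear bijection
$\Phi\colon\cA((D^{-1}))\to\cA((z^{-1}))$ by
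$\Phi(\sum c_kL^k)=\sum c_kz^k$, and put
\begin{equation*}
  p(z)=\Phi(D)=\sum_{k\ge-1}p_kz^{-k},\qquad p_{-1}=1/a.
\end{equation*}
Then $\Phi(PQ)=P(D+p)\Phi(Q)$, where $P(D+p)$ is the result of
substituting $D+p$ for~$D$ in~$P$. The $p_k$ are the \emph{canonical
densities}.

\begin{definition}[cf.~{\cite[Definition~7]{HS}}]
  Equation~\eqref{eq:main} is \emph{C-integrable} if the $p_k$ span a
  finite-dimensional subspace of $\cA/D\cA$, and \emph{S-integrable}
  otherwise.
\end{definition}

Consider the vector field
\begin{equation*}
  X(z)=\sum_jP_j(z)\pd{}{u_j},\qquad P_j=(D+p)^j(1).
\end{equation*}
We have $X(z)f=\Phi(\ell_f)$, and so $\deg X(z)f=\ord f$. Put
$q_G(z)=X(z)G$. Each of the conditions $\Ev_G(L)=[\ell_G,L]$ and
$\Ev_G(p)=D(q_G)$ is equivalent to
\begin{equation}\label{eq:Phi}
  \Phi(\Ev_G(P)+P\ell_G)=(\Ev_G+q_G)\Phi(P)\quad\text{for all }P.
\end{equation}
Indeed, they are the cases $P=L$ and $P=D$, and the general case
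follows on expanding $P$ in powers of $L$ or of~$D$. Let $\cH$ be the
space of all $G\in\cA$ satisfying~\eqref{eq:Phi}. It contains~$F$. The
next statement is proved in the Appendix.

\begin{proposition}\label{prop:H}
  The space $\cH$ contains functions of arbitrarily high order.
\end{proposition}

For $G\in\cH$, the operators $D+p$ and $\Ev_G+q_G$ commute, and
\begin{equation}\label{eq:X}
  X\circ D=(D+p)\circ X,\qquad X\circ\Ev_G=(\Ev_G+q_G)\circ X.
\end{equation}
Since $D(q_G)=O(z)$, for $G\in\cH$ of order $m\ge2$ there is a
polynomial $\omega_G\in\CC[z]$ of degree~$m$ such that
\begin{equation}\label{eq:omega}
  q_G=\omega_G(z)+O(z),\qquad \ord(\ell_G-\omega_G(L))\le1.
\end{equation}

A series with coefficients in~$\CC$ will be called \emph{constant}; we
put $\Bbbk=\CC((z^{-1}))$. One may replace $L$ by $f(L)$, where
$f=z+O(1)\in\Bbbk$. This is a change of the parameter~$z$ in all our
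series, and it affects neither $\cH$ nor the span of the~$p_k$.

\section{Second and third variations}
\label{sec:var}

\subsubsection*{The series $\Gamma$ and $\Xi$}
For $k=2,3$, let $\cL_k=\cA((z_k^{-1}))\cdots((z_1^{-1}))$. The operator
$D+p(z_2)$ is invertible on $\cA((z_2^{-1}))$. Hence the first of the
equations
\begin{equation}\label{eq:Gamma}
  (D+p(z_2))\Gamma=X(z_2)p(z_1),\qquad
  (\Ev_G+q_G(z_2))\Gamma=X(z_2)q_G(z_1)
\end{equation}
defines a series $\Gamma(z_1,z_2)\in\cL_2$ of degree at most~$1$
in~$z_1$. The second holds for all $G\in\cH$, as one sees by applying
$D+p(z_2)$ to it. We write $\Gamma_{ij}=\Gamma(z_i,z_j)$.

Introduce symbols $\psi_i$ with $D\psi_i=p(z_i)\psi_i$ and
$\Ev_G\psi_i=q_G(z_i)\psi_i$; they are formal solutions of the
linearized equation. Put $\hat X_j=\psi_jX(z_j)$ and
$\hat X_j\psi_i=\Gamma_{ij}\psi_i\psi_j$ for $i<j$. By \eqref{eq:X}
and~\eqref{eq:Gamma}, the derivations $\hat X_j$ commute with $D$
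and~$\Ev_G$. Define $Y=Y(z_1,z_2)$ and $\Xi\in\cL_3$ by
$\hat X_2\hat X_1f=\psi_1\psi_2Yf$ and
$\hat X_3\hat X_2\hat X_1u=\psi_1\psi_2\psi_3\Xi$. With
$f_{ij}=\partial^2f/\partial u_i\partial u_j$, we get
\begin{align}
  Yf&=X(z_2)X(z_1)f+\Gamma\,X(z_1)f\label{eq:Y1}\\
  &=\ell_f(D+p(z_1)+p(z_2))\,\Gamma
  +\sum f_{ij}P_i(z_1)P_j(z_2),\label{eq:Y2}\\
  \Xi&=X(z_3)\Gamma_{12}+\Gamma_{12}(\Gamma_{13}+\Gamma_{23}).\label{eq:Xi}
\end{align}
The series $\Theta=\Xi-\Gamma_{12}\Gamma_{13}$ equals
$\hat X_3(\psi_2\Gamma_{12})/\psi_2\psi_3$. So it has the form
$\Theta=\sum_{k\ge-1}\Theta_k(z_2,z_3)z_1^{-k}$, and
by~\eqref{eq:Gamma}
\begin{equation}\label{eq:Theta}
  \begin{aligned}
    (D+p(z_2)+p(z_3))\Theta&=Y(z_2,z_3)p(z_1),\\
    (\Ev_G+q_G(z_2)+q_G(z_3))\Theta&=Y(z_2,z_3)q_G(z_1).
  \end{aligned}
\end{equation}

For $G\in\cH$ consider on $\cL_k$ the operator
\begin{equation*}
  \Lambda_G=\Ev_G+\sum_{i=1}^kq_G(z_i)
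  -\ell_G\Bigl(D+\sum_{i=1}^kp(z_i)\Bigr).
\end{equation*}
Applying the $\hat X_j$ to the equality $\Ev_G(u)=G$, we obtain
\begin{equation}\label{eq:Lambda}
  \begin{aligned}
    \Lambda_G\Gamma&=\sum G_{ij}P_i(z_1)P_j(z_2),\\
    \Lambda_G\Xi&=\sum G_{ijl}P_i(z_1)P_j(z_2)P_l(z_3)\\
    &\quad+\sum G_{ij}P_i(z_3)(D+p(z_1)+p(z_2))^j\Gamma_{12}+\dotsb,
  \end{aligned}
\end{equation}
where the dots stand for the two similar sums with $\Gamma_{13}$ and
$\Gamma_{23}$.

\subsubsection*{Rationality}
Let $\cR_k$ be the ring of formal sums $R=\sum_{d\le d_0}R_d$ whose
\emph{components} $R_d\in\cA\otimes\CC(z_1,\dots,z_k)$ are homogeneous
of degree~$d$ and have as denominators products of linear forms $z_i$
and $z_i-\eta z_j$, $\eta\in\CC^*$. The largest $d$ with $R_d\ne0$ is
$\deg R$. By a \emph{pole} of $R$ we mean a pole of some component
along $z_i=\eta z_j$ with $\eta\ne0$. Thus $R$ has no poles if and only
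if its components are Laurent polynomials. Expansions and residues are
taken componentwise. From now on
\begin{equation*}
  \eps=e^{\pi i/3},\qquad\zeta=\eps^2,\qquad\text{so that}\quad
  1+\zeta=\eps,\quad\zeta\eps=-1.
\end{equation*}

\begin{proposition}\label{prop:rat}
  The series $\Gamma$ and $\Xi$ are the expansions, for
  $|z_1|\gg|z_2|\gg|z_3|$, of symmetric elements of $\cR_2$
  and~$\cR_3$. These can have poles only along $z_i=-z_j$ and
  $z_i=\zeta^{\pm1}z_j$.
\end{proposition}

\begin{proof}
  Take $G\in\cH$ with $\omega_G=cz^m+\dotsb$, $m\ge2$. In every
  monomial $z_1^{i_1}\cdots z_k^{i_k}$ of $\Lambda_G$, the sums
  $i_1+\dots+i_j$ are at most~$m$. The terms with $i_1=m$ cancel, and
  the coefficient of $z_1^{m-1}$ is $-mca(D+p(z_2)+\dots+p(z_k))$.
  Therefore $\Lambda_G$ is $-mc\,z_1^{m-1}z_2$ times a power series in
  $z_2/z_1,\dots,z_k/z_{k-1},1/z_k$ with operator coefficients and
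  free term~$1$. So $\Lambda_G$ is injective on~$\cL_k$, and it is
  bijective on the subring of power series in these variables
  multiplied by monomials. By~\eqref{eq:Lambda}, first $\Gamma$ and
  then $\Xi$ lie in this subring. In particular, their total degrees
  are bounded above.

  The top homogeneous component of $\Lambda_G$ is multiplication by
  \begin{equation}\label{eq:top}
    c\,(z_1^m+\dots+z_k^m-z_0^m),\qquad z_0=z_1+\dots+z_k.
  \end{equation}
  Descending induction on the degree in~\eqref{eq:Lambda} now shows
  that the components of $\Gamma$ and $\Xi$ are rational and symmetric.
  An irreducible factor of a denominator either occurs in a denominator
  on the right-hand side or divides~\eqref{eq:top} for every~$G$, and
  hence for infinitely many~$m$.

  Suppose that \eqref{eq:top} vanishes for infinitely many~$m$ at a
  point where all $z_i$ and $z_i+z_j$ ($i,j\ge1$) are nonzero. By the
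  Skolem--Mahler--Lech theorem~\cite{Lech}, it vanishes there for all
  $m$ in an arithmetic progression, with difference~$d$ say. By the
  Vandermonde determinant, each nonzero number among
  $z_0^d,\dots,z_k^d$ then occurs at least twice. For $k=2$ this gives
  $|z_1|=|z_2|=|z_1+z_2|$, that is, $z_2=\zeta^{\pm1}z_1$. For $k=3$,
  either $z_0=0$ and the ratios of $z_1,z_2,z_3$ are roots of unity,
  or, after renumbering, $z_0=\eta z_1$ and $z_2=\eta'z_3$ with roots
  of unity $\eta$ and $\eta'\ne-1$. This leaves countably many points
  of the projective plane, and so no curve.
\end{proof}

We regard $\Gamma$, $Yf$, and $\Xi$ as symmetric elements of~$\cR_k$.
The full expansion of an element of $\cR_3$ can be computed by
expanding first at $z_3=0$, or first at $z_1=\infty$. Hence
\eqref{eq:Xi} holds between the expansions at $z_3=0$, and
\eqref{eq:Theta} between those at $z_1=\infty$, with coefficients
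in~$\cR_2$. Taking polar parts along $z_2=\eta z_1$ commutes with
expanding in~$z_3$. Thus \eqref{eq:Xi} implies:
\begin{itemize}
\item[($*$)] if $A(z_1,z_2)$ is a constant series without poles and
  $A\Gamma$ is regular along $z_2=\eta z_1$, then so is $A\Xi$.
\end{itemize}

\section{Resonances}
\label{sec:res}

If $R$ has at most a simple pole along $z_2=\eta z_1$, we put
\begin{equation*}
  \Res_\eta R=\frac{z_2-\eta z_1}{z_2}\,R\Big|_{z_1=z,\ z_2=\eta z}.
\end{equation*}
This is the residue of $R\,dz_2/z_2$. For symmetric $R$,
\begin{equation}\label{eq:antisym}
  (\Res_{\eta^{-1}}R)(z)=-(\Res_\eta R)(\eta^{-1}z).
\end{equation}

\begin{proposition}\label{prop:simple}
  The parameter $z$ can be chosen so that all poles of $\Gamma$ and
  $\Xi$ are simple and $w(z)=\Res_\zeta\Gamma$ satisfies, for
  $G\in\cH$ and $f\in\cA$,
  \begin{gather}
    \begin{aligned}
      D(w)&=(p(\eps z)-p(z)-p(\zeta z))\,w,\\
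      \Ev_G(w)&=(q_G(\eps z)-q_G(z)-q_G(\zeta z))\,w,
    \end{aligned}\label{eq:w}\\
    \Res_\zeta Yf=w\,X(\eps z)f,\qquad
    \Res_\zeta\Xi=w\,\Gamma(\eps z,z_3).\label{eq:fusion}
  \end{gather}
  The same relations hold with $\zeta,\eps$ replaced by their inverses.
\end{proposition}

\begin{proof}
  To study the line $z_2=\eta z_1$, put $z_1=z$ and
  $z_2=(\eta+\kappa)z$. Let $\gamma$ be the image of $\Gamma$ in the
  space of polar parts
  $\bigl(\cA((\kappa))/\cA[[\kappa]]\bigr)((z^{-1}))$, which we equip
  with the topology defined by the degree in~$z$. Assume $\gamma\ne0$
  and put $e=\deg\gamma$. By~\eqref{eq:Lambda}, $\Lambda_G\gamma=0$ for
  all $G\in\cH$. We shall let $m=\ord G$ tend to infinity and use the
  following observation.

  Let $f_j\in\CC[[\kappa,z^{-1}]]$ be such that $f_j\gamma\to0$ and the
  restriction of $f_j$ to $z^{-1}=0$ vanishes at $\kappa=0$ to order at
  most~$r$. Then \emph{$\gamma$ is annihilated by a nonzero polynomial
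  in~$\kappa$ over $\Bbbk$ of degree at most~$r$}. Indeed, by the
  Weierstrass preparation theorem we may take the $f_j$ to be monic
  polynomials of degree~$r$. So $\kappa^r\gamma$ lies in the closure of
  the $\Bbbk$-span of $\gamma,\dots,\kappa^{r-1}\gamma$, and this span
  is closed because $\Bbbk$ is complete. Moreover, the roots of the
  minimal polynomial have negative degree, since $\kappa^j\gamma\to0$.

  \emph{Step 1\textup{:} $\eta=-1$.} Write
  $\gamma=\sum_{i\ge0}\gamma_iz^{e-i}$. The polynomial~\eqref{eq:top}
  vanishes on the line to order at most one, so induction on~$i$ gives
  $\kappa^{i+1}\gamma_i=0$. Hence $\deg\nu^j\gamma\le e$ for
  all~$j\ge0$, where $\nu=z_1+z_2=\kappa z$. The terms of degree one
  in $p$ and in $q_G-\omega_G$ enter $\Lambda_G$ only through~$\nu$.
  Therefore $\Lambda_G-\omega_G(z_1)-\omega_G(z_2)$ is a power series
  in~$\nu$ whose coefficients are operators of degree at most~$0$, and
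  \begin{equation*}
    \deg\bigl(z^{-m}(\omega_G(z_1)+\omega_G(z_2))\gamma\bigr)\le e-m.
  \end{equation*}
  By the observation with $r=1$, $(z_2-\iota(z_1))\gamma=0$ for some
  $\iota=-z+O(1)\in\Bbbk$. By symmetry $(z_1-\iota(z_2))\gamma=0$, so
  $\iota(\iota(z))=z$. Taking $(z-\iota(z))/2$ as a new parameter, we
  get $\iota(z)=-z$. From now on $\iota(z)=-z$, and
  $(z_1+z_2)\Gamma$ is regular along this line, whether $\gamma$
  vanishes or not.

  \emph{Step 2\textup{:} $\eta=\zeta$.} As $\gamma\ne0$, the
  polynomial~\eqref{eq:top} vanishes on the line:
  $1+\zeta^m=\eps^m$. The operator $\tilde D=D+p(z_1)+p(z_2)$ has the
  invertible top component $(\eps+\kappa)z/a$, so
  $\tilde L=L(\tilde D)$ acts on polar parts. Let
  $\tau_G=z(\eps+\dotsb)\in z\,\CC[[\kappa,z^{-1}]]$ be the solution of
  $\omega_G(\tau_G)=\omega_G(z_1)+\omega_G(z_2)$.
  By~\eqref{eq:omega}, $\Lambda_G$ differs from
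  $\omega_G(\tau_G)-\omega_G(\tilde L)$ by an operator of degree at
  most~$1$. The quotient of $\omega_G(\tau_G)-\omega_G(\tilde L)$ by
  $\tau_G-\tilde L$ has degree $m-1$ and an invertible top component.
  Consequently,
  \begin{equation}\label{eq:approx}
    \deg(\tilde L-\tau_G)\gamma\le\deg\gamma+2-m,
  \end{equation}
  and $(\tau_G-\tau_{G'})\gamma\to0$ as the orders $m\ne m'$ of $G$ and
  $G'$ grow. At $z^{-1}=0$ we have
  $\tau_G/z=(1+(\zeta+\kappa)^m)^{1/m}$. The second derivative of this
  function at $\kappa=0$ is $(m-1)\zeta^{m-2}\eps^{1-2m}$, of modulus
  $m-1$. So the observation applies to $(\tau_G-\tau_{G'})/z$ with
  $r=2$.

  \emph{Step 3.} Write the minimal polynomial from Step~2 as a monic
  polynomial $A(z_1,z_2)$ in~$z_2$. Let $\sigma(z)=\zeta z+\dotsb$ be a
  root of it; for the moment we allow half-integer powers of~$z$. By
  minimality, $w=(A\Gamma)|_{z_2=\sigma(z)}$ is nonzero. It satisfies
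  $\Lambda_Gw=0$ with $z_2=\sigma(z)$, so \eqref{eq:approx} holds for
  $w$ as well. Hence the series $\tau_G|_{z_2=\sigma(z)}$ converge to a
  constant series $\tau=\eps z+\dotsb$, and $\tilde Lw=\tau w$. It
  follows that
  \begin{equation}\label{eq:eigen}
    P(\tilde D)\,w=\Phi(P)(\tau)\,w\quad\text{for all }P.
  \end{equation}
  For $P=D$ this reads $D(w)/w=p(\tau)-p(z)-p(\sigma)$. Apply $X(z_3)$
  and invert $D+p(z_3)$ to get
  $X(z_3)w/w=\Gamma(\tau,z_3)-\Gamma(z,z_3)-\Gamma(\sigma,z_3)$. Now
  \eqref{eq:Xi} gives
  \begin{equation}\label{eq:AXi}
    (A\Xi)|_{z_2=\sigma(z)}=w\,\Gamma(\tau(z),z_3).
  \end{equation}

  Of the planes listed in Proposition~\ref{prop:rat}, only
  $z_2=\zeta z_1$ and $z_3=-z_1$ contain the point $(1,\zeta,-1)$. By
  ($*$), symmetry, and Step~1, $(z_1+z_3)A\Xi$ is regular there. So
  $(z+z_3)\Gamma(\tau(z),z_3)$ is regular along $z_3=-z$. Since
  $\zeta\eps=-1$, this means that $z_2+\tau^{-1}(z_1)$
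  annihilates~$\gamma$. Thus $A$ has degree one, no half-integer powers
  occur, and $\sigma\circ\tau=\iota$.

  On the line $z_2=\zeta^{-1}z_1$, symmetry replaces $\sigma$ and
  $\tau$ by $\sigma^{-1}$ and $\tau\circ\sigma^{-1}$. The same argument
  gives $\sigma^{-1}\circ\tau\circ\sigma^{-1}=\iota$. Eliminating
  $\tau$, we find $\iota\circ\sigma\circ\iota=\sigma^{-2}$, and
  conjugating by $\iota$ once more, $\sigma=\sigma^4$. So $\sigma$ has
  order three and commutes with~$\iota$, while $\tau^2=\sigma$ and
  $\tau^3=\iota$. In the parameter
  $\frac16\sum_{j=0}^5\eps^{-j}\tau^j(z)$ we have $\tau(z)=\eps z$,
  $\sigma(z)=\zeta z$, and $\iota(z)=-z$. All poles of $\Gamma$ are
  now simple, and by ($*$) so are those of~$\Xi$. Our $w$ differs from
  $\Res_\zeta\Gamma$ by a constant series factor. Relations
  \eqref{eq:w} and~\eqref{eq:fusion} follow from \eqref{eq:eigen},
  $\Lambda_Gw=0$, \eqref{eq:Y2}, and~\eqref{eq:AXi}.
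\end{proof}

\subsubsection*{The residue along $z_1+z_2=0$}
Fix such a parameter and put
\begin{gather*}
  \phi(z)=\Res_{-1}\Gamma,\qquad
  \Delta(z,\xi)=\Res_{-1}\Xi(z_1,z_2,\xi)\in\cR_2,\\
  s=p(z)+p(-z),\qquad r_G=q_G(z)+q_G(-z).
\end{gather*}
By~\eqref{eq:antisym}, $\phi$ and $\Delta$ are odd in~$z$. From
\eqref{eq:Y2} and~\eqref{eq:Lambda} we get
\begin{equation}\label{eq:Z}
  Z(z)f:=\Res_{-1}Yf=\ell_f(D+s)\,\phi,\qquad
  (\Ev_G+r_G)\phi=Z(z)G.
\end{equation}
Since $s=O(1)$, we have $\deg Z(z)f\le\deg\phi$ for \emph{all}~$f$.
By~\eqref{eq:Xi}, the expansion of $\Delta$ at $\xi=0$ is
\begin{equation}\label{eq:Delta0}
  \Delta=X(\xi)\phi+\phi\,(\Gamma(z,\xi)+\Gamma(-z,\xi)).
\end{equation}
By symmetry of $\Xi$, the expansion at $\xi=\infty$ is
$\sum_{k\ge-1}\Delta_k(z)\xi^{-k}$ with $\Delta_k=\Res_{-1}\Theta_k$.
By~\eqref{eq:Theta}, it satisfies
\begin{equation}\label{eq:Deltainf}
  (D+s)\Delta=Z(z)p(\xi),\qquad(\Ev_G+r_G)\Delta=Z(z)q_G(\xi).
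\end{equation}

The poles of $\Delta$ lie on the lines $\xi=\eta z$ with $\eta^6=1$,
and with $\eta^2=1$ if $w=0$. Each line comes from a single polar plane
of~$\Xi$, so the poles are simple. Put $R_\eta(z)=\Res_\eta\Delta$. If
the expansion at $\xi=\infty$ of an element of $\cR_2$ has bounded
degree in~$z$, then each of its components is a finite sum, and the
element has no poles. This applies to~\eqref{eq:Deltainf}, whence
\begin{equation}\label{eq:R1}
  (D+s)R_\eta=0,\qquad(\Ev_G+r_G)R_\eta=0.
\end{equation}
Next, $\Delta$ is odd in~$z$, and the two residues of $\Xi$ at the
point $(1,\zeta,-1)$ may be taken in either order.
With~\eqref{eq:fusion}, this gives
\begin{equation}\label{eq:R2}
  R_{-\eta}(z)=-R_\eta(-z),\qquad R_\zeta(z)=w(z)\,w(\eps z),
\end{equation}
and the similar formula for~$R_{\zeta^{-1}}$.

\begin{proposition}\label{prop:dich}
  Equation~\eqref{eq:main} is C-integrable if and only if $\Delta$ has
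  no poles. In this case $w=0$ and $\deg\Delta_k\le\deg\phi+1$ for
  all~$k$.
\end{proposition}

\begin{proof}
  Let $p_k=\sum_{i\in I}c_{ik}p_i+D(f_k)$ with $I$ finite. Then
  $\Theta_k=\sum c_{ik}\Theta_i+Yf_k$ by~\eqref{eq:Theta}. So the
  series $\Delta_k=\sum c_{ik}\Delta_i+Zf_k$ have bounded degrees, and
  $\Delta$ has no poles.

  Conversely, let $\Delta$ have no poles. Then $w=0$
  by~\eqref{eq:R2}. The two expansions of $\Delta$ coincide, so
  \eqref{eq:Delta0} gives the bound for $\deg\Delta_k$. Suppose that
  $p_k=\rho+D(f)$, where $\ord\rho=j>\max(0,\deg\Gamma)$ and
  $\rho_{jj}\ne0$. We have
  \begin{equation*}
    (D+p(z_1)+p(z_2))(\Theta_k-Yf)=Y\rho.
  \end{equation*}
  By~\eqref{eq:Y2}, the top component of $\Theta_k-Yf$ is therefore
  $\rho_{jj}a^{1-2j}(z_1z_2)^j/(z_1+z_2)$. Its residue has degree
  $2j-1$, whereas $\deg(\Delta_k-Zf)\le\deg\phi+1$. So $j$ is bounded,
  and the functions $\chi_k=\delta p_k/\delta u$ have order at most
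  some~$d$.

  Since $\Ev_G(p_k)\in D\cA$, we have
  $\Ev_G(\chi_k)+\ell_G^*(\chi_k)=0$ for $G\in\cH$. Take $d+2$
  functions $G_i\in\cH$ of distinct positive orders. A nontrivial
  combination $\sum b_i\Ev_{G_i}$ with $b_i\in\cF$ kills
  $u_0,\dots,u_d$. Hence all $\chi_k$ solve the nontrivial linear
  ordinary differential equation $\sum b_i\ell_{G_i}^*(\chi)=0$ over
  the differential field~$\cF$, and they span a finite-dimensional
  space over~$\CC$.
\end{proof}

\section{The hierarchy of an S-integrable equation}
\label{sec:hier}

In this section and the next, \eqref{eq:main} is S-integrable. Put
$h=2$ if $w=0$ and $h=6$ otherwise, and let $S$ be the set of integers
prime to~$h$.

\begin{theorem}\label{thm:orders}
  An S-integrable equation has pairwise commuting symmetries
  $K_k\in\cH$, $k\in S$, vanishing for $k\ll0$ and such that
  \begin{equation}\label{eq:K}
    X(z)K_k=hz^k+O(z).
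  \end{equation}
  Thus $\ord K_k=k$ for $k\ge2$, and the equation has a symmetry of
  order $3$ or~$5$. Moreover, $n\in S$, and $F$ is a linear combination
  of the $K_k$ plus a symmetry of order at most~$1$.
\end{theorem}

\begin{proof}
  \emph{Normalization.} By Proposition~\ref{prop:dich}, some $R_\eta$
  is nonzero. By~\eqref{eq:R1}, $-2p_0$ is the logarithmic derivative
  of its leading coefficient. So $p_0=D(f_0)$ with $f_0\in\cA$, and the
  leading coefficients of $R_\eta$ and $w$ are constant multiples of
  $e^{-2f_0}$ and~$e^{-f_0}$. Take the logarithms of $R_\eta$ and (if
  $h=6$) of~$w$, after removing the leading power of~$z$. The
  coefficients of $z^{-k}$ in $p$ and $q_G$ enter \eqref{eq:R1} with
  the factor $1+(-1)^k$, and \eqref{eq:w} with the factor
  \begin{equation}\label{eq:factor}
    \eps^{-k}-1-\zeta^{-k},
  \end{equation}
  which vanishes only for $k\equiv\pm1\pmod6$. Hence for $k\notin S$
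  these coefficients are $D(f_k)$ and $\Ev_G(f_k)$, where $f_k\in\cA$
  does not depend on $G\in\cH$ and vanishes for $k<0$. Put
  \begin{equation*}
    \beta(z)=c(z)\exp\Bigl(-\sum_{k\notin S}f_kz^{-k}\Bigr),
  \end{equation*}
  with a nonzero $c\in\Bbbk$ to be chosen below. Then
  \begin{equation}\label{eq:circ}
    p^\circ=p+D(\beta)/\beta\ \text{ and }\
    q_G^\circ=q_G+\Ev_G(\beta)/\beta\
    \text{ contain only powers $z^k$, $k\in S$.}
  \end{equation}

  \emph{The symmetries.} Denote by $\phi^\circ$, $\Delta^\circ$,
  $R_\eta^\circ$ the quotients of $\phi$, $\Delta$, $R_\eta$ by
  $b=\beta(z)\beta(-z)$, and write $\phi^\circ=\sum_kK_kz^{-k}$.
  By~\eqref{eq:circ}, $D(b)=-sb$ and $\Ev_G(b)=-r_Gb$, and hence
  $X(\xi)b=-(\Gamma(z,\xi)+\Gamma(-z,\xi))b$. So the $R_\eta^\circ$ are
  constant. Formulas~\eqref{eq:Z} say that $Z=b\,\Ev_{\phi^\circ}$ and
  that the $K_k$ commute with all $G\in\cH$. Formulas \eqref{eq:Delta0}
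  and~\eqref{eq:Deltainf} become
  \begin{equation*}
    X(\xi)\phi^\circ=\Delta^\circ\ \text{ at }\xi=0,\qquad
    \Ev_{\phi^\circ}(p(\xi))=D(\Delta^\circ)\ \text{ at }\xi=\infty.
  \end{equation*}
  As $D(\Delta^\circ)$ has no poles, its two expansions agree.
  Therefore $K_k\in\cH$, and the $K_k$ commute with each other.

  The series $\Delta^\circ-\sum_\eta R^\circ_\eta\,\xi/(\xi-\eta z)$
  has no poles and is $O(\xi)$ at $\xi=\infty$. Expanding at $\xi=0$,
  we find
  \begin{equation}\label{eq:symbols}
    X(\xi)\phi^\circ=-\sum_{k\ge2}\frac{\xi^k}{z^k}
    \sum_{\eta^h=1}\eta^{-k}R_\eta^\circ(z)+O(\xi),
  \end{equation}
  where $O(\xi)$ stands for terms of degree at most~$1$ in~$\xi$. By
  \eqref{eq:circ} for $G=K_j$, the inner sum vanishes for $k\notin S$.
  Thus $R^\circ_\eta=c_+(z)\eta+c_-(z)\eta^{-1}$ with $c_\pm\in\Bbbk$.
  In particular $R^\circ_{-\eta}=-R^\circ_\eta$, and by~\eqref{eq:R2}
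  all $R_\eta^\circ$ are even in~$z$.

  \emph{The case $h=2$.} Every nonzero even constant series has the
  form $c(z)c(-z)$, so we can choose $c$ with $R^\circ_\eta=-\eta$.
  Then \eqref{eq:symbols} gives~\eqref{eq:K}.

  \emph{The case $h=6$.} By \eqref{eq:w} and~\eqref{eq:circ}, the
  series
  \begin{equation*}
    w^\circ(z)=\frac{w(z)\,\beta(\eps z)}{\beta(z)\,\beta(\zeta z)}
  \end{equation*}
  is constant, and $R^\circ_\zeta=w^\circ(z)w^\circ(\eps z)$
  by~\eqref{eq:R2}. Write
  $w^\circ=w_0z^d\exp\sum_{k\ge1}w_kz^{-k}$. Since $R_\zeta^\circ$ is
  even, $(1+\eps^{-k})w_k=0$ for odd~$k$, so $w_k=0$ for $k\in S$. The
  choice of $c$ multiplies $w^\circ$ by $c(\eps z)/c(z)c(\zeta z)$. As
  \eqref{eq:factor} is nonzero for $k\notin S$, we can achieve
  $w^\circ=1$. By~\eqref{eq:antisym}, the analogue of $w^\circ$ for
  $\zeta^{-1}$ is then~$-1$. Hence
  $R^\circ_\zeta=R^\circ_{\zeta^{-1}}=1$, which forces
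  $R^\circ_\eta=-\eta-\eta^{-1}$. Again \eqref{eq:symbols}
  gives~\eqref{eq:K}.

  The last assertion follows from \eqref{eq:K} and \eqref{eq:circ} for
  $G=F$.
\end{proof}

We keep this choice of~$\beta$, and put $X^\circ=X/\beta$ and
$Y^\circ=Y/\beta(z_1)\beta(z_2)$. By \eqref{eq:Z}
and~\eqref{eq:fusion},
\begin{equation}\label{eq:ope}
  \Res_{-1}Y^\circ f=\Ev_{\phi^\circ(z)}(f),\qquad
  \Res_{\zeta^{\pm1}}Y^\circ f=\pm X^\circ(\eps^{\pm1}z)f\quad
  (\text{if }h=6).
\end{equation}

\begin{proposition}\label{prop:vanish}
  The series $\phi^\circ$ contains only powers $z^{-k}$ with $k\in S$.
\end{proposition}

\begin{proof}
  The series is odd, so we may assume $h=6$. Near the line through
  $(1,\zeta,\zeta^2)$ put $l_i=\log(z_{i+1}/\zeta z_i)$, $i\in\ZZ/3\ZZ$;
  then $l_1+l_2+l_3=0$. By~\eqref{eq:fusion}, the residue of $\Xi$
  along $l_1=0$ has only a simple pole on this line. So the components
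  of $l_1l_2l_3\Xi$ vanish on the line, and those of $\Xi$ have the
  form $f/l_1l_2+g/l_2l_3$ with regular $f,g$. For such a function, the
  three iterated residues, first in $l_i$ and then in $l_{i+1}$, add up
  to zero. By \eqref{eq:fusion}, symmetry, and $w^\circ=1$, this says
  that
  $\phi^\circ(\eps z)+\phi^\circ(\eps^3z)+\phi^\circ(\eps^5z)=0$.
  Hence the powers divisible by~$3$ are absent.
\end{proof}

\begin{remark}
  Formulas \eqref{eq:K} and~\eqref{eq:ope} mirror the commutation
  relations of the principally graded loop algebras $A_1^{(1)}$ and
  $A_2^{(2)}$, which underlie the scalar hierarchies of Drinfeld and
  Sokolov~\cite{DS}. The forms $T_N$ below are modelled on the Casimir
  element. The proofs do not use this analogy.
\end{remark}

\section{Hamiltonian operators}
\label{sec:ham}

For nonlocal operators we use the definition of De Sole and
Kac~\cite[Section~4]{DSK}. Let $A$ be a skew-adjoint pseudodifferential
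operator that is a ratio of differential operators; weakly nonlocal
operators are such ratios. Let $\{f_\lambda g\}$ be the symbol of
$\ell_gA\ell_f^*$, and put
\begin{equation*}
  J(f,g,k)=\{f_\lambda\{g_\mu k\}\}-\{g_\mu\{f_\lambda k\}\}
  -\{\{f_\lambda g\}_{\lambda+\mu}k\}.
\end{equation*}
It is shown in~\cite{DSK} that $J(f,g,k)$ lies in
$\cF[[\lambda^{-1},\mu^{-1},(\lambda+\mu)^{-1}]][\lambda,\mu]$ and is
obtained from $J(u,u,u)$ by composing with $\ell_f^*$, $\ell_g^*$,
$\ell_k$ in the three slots. The operator $A$ is \emph{Hamiltonian} if
$J=0$. As in~\cite{KKV}, the equation $u_t=G$ is \emph{Hamiltonian with
respect to~$A$} if
\begin{equation}\label{eq:inv}
  \Ev_G(A)=\ell_GA+A\ell_G^*;
\end{equation}
a Hamiltonian functional is not required. For $G=F$ this
is~\eqref{eq:kkv}.

\begin{theorem}\label{thm:ham}
  Let \eqref{eq:main} be S-integrable. For every sufficiently large
  multiple $N$ of~$h$ there is a Hamiltonian operator
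  \begin{equation}\label{eq:AN}
    A_N=B_N+\frac1h\sum_{0<M\le N,\ h\mid M}c_{NM}
    \sum_{i+j=M}K_iD^{-1}\circ K_j,
  \end{equation}
  where $c_{NM}\in\CC$, $c_{NN}=1$, and $B_N$ is a differential
  operator of order $N-2\deg\beta-1$. These operators are pairwise
  compatible. Equation~\eqref{eq:main} and all equations $u_t=K_k$ are
  Hamiltonian with respect to each of them.
\end{theorem}

\subsubsection*{Formal solutions}
For $g\in\Bbbk$ and pseudodifferential operators $P$, $Q$ put
\begin{equation*}
  \langle P,Q\rangle_g=[z^0]\;
  \frac{g(z)\,\Phi(P)(z)\,\Phi(Q)(-z)}{\beta(z)\,\beta(-z)},
\end{equation*}
where $[z^0]$ is the coefficient of~$z^0$. This pairing is continuous
and $\cA$-bilinear. Since $p^\circ$ is odd,
$D\langle P,Q\rangle_g=\langle DP,Q\rangle_g+\langle P,DQ\rangle_g$. A
pairing with these properties is determined by its values at $Q=1$.
Hence
\begin{equation*}
  \langle P,Q\rangle_g=\res(PH_gQ^*),\qquad
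  H_g=\sum_{i\in\ZZ}D^{-1-i}\circ\langle D^i,1\rangle_g,
\end{equation*}
where $\res$ is the coefficient of~$D^{-1}$. The operator $H_g$ has
order $\deg g-2\deg\beta-1$ and is skew-adjoint for even~$g$. It
satisfies~\eqref{eq:inv} for all $G\in\cH$, by~\eqref{eq:Phi} and
because $q_G^\circ$ is odd. We have to choose $g$ so that the negative
part $(H_g)_-$ is the tail in~\eqref{eq:AN}.

\subsubsection*{The obstruction}
For a positive multiple $N$ of~$h$ put
\begin{equation*}
  C_N=(H_{z^N})_--\frac1h\sum_{i+j=N}K_iD^{-1}\circ K_j.
\end{equation*}
Let $\theta_j=du_j-u_{j+1}dx$ be the Cartan forms, on which $D$ and
$\Ev_G$ act by Lie derivatives. For differential operators $P$, $Q$ put
$T_N(P\theta_0,Q\theta_0)=\res(PC_NQ^*)$. This is a symmetric bilinear
form on Cartan forms, and it commutes with $D$ and with all $\Ev_G$,
$G\in\cH$.

\begin{proposition}\label{prop:bounded}
  For each $j$, the order of the function $T_N(\theta_j,\theta_j)$ is
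  bounded independently of~$N$.
\end{proposition}

\begin{proof}
  Put $f=u_j$. The function in question is
  \begin{equation}\label{eq:TN}
    [z^0]\,z^NX^\circ(z)f\cdot X^\circ(-z)f
    -\frac1h\sum_{i\in S}\Ev_{K_i}(f)\,\Ev_{K_{N-i}}(f).
  \end{equation}
  We apply $X^\circ(\xi)$ to it and compute modulo series whose degree
  in $\xi$ is bounded independently of~$N$.

  By \eqref{eq:Y1} and~\eqref{eq:Gamma},
  \begin{equation*}
    X^\circ(\xi)X^\circ(z)f=Y^\circ(z,\xi)f-\Gamma^\circ X^\circ(z)f,
    \qquad
    \beta(\xi)\Gamma^\circ=(D+p(\xi))^{-1}X(\xi)p^\circ(z).
  \end{equation*}
  Since $\Gamma^\circ$ is odd in~$z$ and $N$ is even, the first term
  of~\eqref{eq:TN} gives twice the coefficient of $z^0$ in the
  expansion at $z=\infty$ of
  \begin{equation*}
    R=z^N\,Y^\circ(\xi,z)f\cdot X^\circ(-z)f\in\cR_2.
  \end{equation*}
  By~\eqref{eq:Y1} with $z_1=\xi$, the expansion of $R$ at $z=0$ has
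  bounded degree in~$\xi$. The coefficients of $z^0$ in the two
  expansions differ by the sum of the residues of $R\,dz/z$ at the
  poles. By~\eqref{eq:ope}, the residues at $z=\zeta^{\pm1}\xi$, which
  are present only for $h=6$, are
  $\pm\xi^NX^\circ(\eps\xi)f\cdot X^\circ(\eps^{-1}\xi)f$, and they
  cancel. The pole $z=-\xi$ remains, so the first term gives
  \begin{equation}\label{eq:cancel}
    2\xi^N\,\Ev_{\phi^\circ(\xi)}(f)\cdot X^\circ(\xi)f.
  \end{equation}

  By \eqref{eq:X} and~\eqref{eq:K},
  $X^\circ(\xi)\Ev_{K_k}(f)\equiv h\xi^kX^\circ(\xi)f$ uniformly in
  $k\in S$. So the second term of~\eqref{eq:TN} gives
  $-2\sum_{i\in S}\xi^{N-i}\Ev_{K_i}(f)\cdot X^\circ(\xi)f$. By
  Proposition~\ref{prop:vanish}, this cancels~\eqref{eq:cancel}.
\end{proof}

Let $\Sigma$ be the symmetric square, over~$\cF$, of the space of Cartan
forms, and let $\Sigma_d$ be the span of the products
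$\theta_i\theta_j$ with $i+j<d$. We regard the $T_N$ as linear maps
$\Sigma\to\cF$.

\begin{proposition}\label{prop:finite}
  For each $d$, the restrictions of the $T_N$ to $\Sigma_d$ span a
  finite-dimensional space over~$\CC$.
\end{proposition}

\begin{proof}
  Identify the associated graded space of $\Sigma$ with $\cF[\nu,\pi]$,
  where $\nu=z_1+z_2$ and $\pi=z_1z_2$, by
  $\theta_i\theta_j\mapsto z_1^iz_2^j+z_1^jz_2^i$. On leading terms,
  $D$ acts as multiplication by~$\nu$, and $\Ev_{K_m}$, $m\ge2$, as
  multiplication by $ha^mQ_m$, where $Q_m=z_1^m+z_2^m$. Let $\Sigma'$
  be the common kernel of the~$T_N$, and $I$ the span of the leading
  terms of its elements. As $\Sigma'$ is $D$-invariant,
  $\nu I\subset I$.

  By Proposition~\ref{prop:bounded}, the functions $T_N(\theta_j^2)$
  with $j\le5$ have order at most some~$r$. For all $m\in S$ beyond
  some~$m_0$, the vector $(K_m,DK_m,\dots,D^rK_m)\in\cF^{r+1}$ is a
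  linear combination of the same vectors with smaller indices. So an
  operator $\Ev_{K_m}-\sum_{k<m}b_k\Ev_{K_k}$, $b_k\in\cF$, kills all
  these functions, and therefore maps $\theta_j^2$ into~$\Sigma'$.
  Thus $\pi^jQ_m\in I$ for $j\le5$ and $m\in S$, $m\ge m_0$. Now
  \begin{equation*}
    \pi^6Q_m=Q_6Q_{m+6}-Q_{m+12},
  \end{equation*}
  and $Q_6$ has degree~$3$ in~$\pi$. By induction, $\pi^jQ_m\in I$ for
  all~$j$. Hence $I$ contains the ideal generated by these~$Q_m$.

  For coprime odd $m$ and $m'$, the polynomials $Q_m/\nu$ and
  $Q_{m'}/\nu$ have no common zero but the origin. So $I$ contains all
  homogeneous multiples of $\nu$ of large degree, and
  $D\Sigma_d\subset\Sigma_d+\Sigma'$ for large~$d$. The $T_N$ then
  induce homomorphisms from the finite-dimensional differential module
  $(\Sigma_d+\Sigma')/\Sigma'$ to~$\cF$. Such homomorphisms form a
  finite-dimensional space over~$\CC$.
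\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:ham}}]
  By Proposition~\ref{prop:finite}, for all large $N$ there is a
  combination $T=\sum_{M\le N}c_{NM}T_M$ with $c_{NN}=1$ that vanishes
  on~$\Sigma_n$. Put $C=\sum c_{NM}C_M$ and $g=\sum c_{NM}z^M$. Then
  $\res(D^iC)=0$ for $0\le i<n$, so $\ord C<-n$. Since $T$ commutes
  with $\Ev_F$, the operator $\Ev_F(C)-\ell_FC-C\ell_F^*$ is
  differential. Its order is negative, so it vanishes. Thus
  $A_N=H_g-C$ satisfies~\eqref{eq:inv} for $G=F$. It has the
  form~\eqref{eq:AN} with $B_N=(H_g)_+$, and it is skew-adjoint. The
  operator $A_NH_1^{-1}$ solves~\eqref{eq:L} and so lies in
  $\CC((L^{-1}))$. Hence \eqref{eq:inv} holds for all $G\in\cH$.

  It remains to check the Jacobi identity for any linear combination
  $A$ of the~$A_N$; for local operators, compare~\cite{KKV2}.
  By~\eqref{eq:inv}, $\Ev_F$ is a derivation of the bracket
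  $\{f_\lambda g\}$. Therefore
  \begin{equation*}
    \Ev_F(J(u,u,u))=J(F,u,u)+J(u,F,u)+J(u,u,F).
  \end{equation*}
  Suppose that $J(u,u,u)$ has a nonzero top homogeneous component
  $J_d$, of degree $d$ in $\lambda,\mu$. In degree $d+n$ the equality
  reads
  \begin{equation*}
    0=a^n\bigl((-\lambda)^n+(-\mu)^n+(\lambda+\mu)^n\bigr)J_d,
  \end{equation*}
  which is impossible for $n\ge2$.
\end{proof}

\begin{remark}
  In particular, every S-integrable equation has a recursion operator
  of positive order that is a ratio of differential operators, namely
  $A_{N+h}A_N^{-1}$.
\end{remark}

\section{Linearization of C-integrable equations}
\label{sec:lin}

\begin{theorem}\label{thm:lin}
  Let \eqref{eq:main} be C-integrable. Consider the finite-dimensional
  covering obtained by adjoining potentials of a basis of the canonical
  conservation laws. Near its generic point there are functions $y$ and
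  $v$, with $D(y)=1/a$, such that, for $\partial_y=aD$ and
  $\partial_t=\Ev_F-\Ev_F(y)\partial_y$\textup{:}
  \begin{enumerate}
  \item $v$ satisfies a linear equation
    $\partial_tv=\sum_{j=0}^nb_j(y)\,\partial_y^jv$\textup{;}
  \item the differentials of $y,v,\partial_yv,\partial_y^2v,\dots$ are
    independent and span a subspace of finite codimension in the space
    of $1$-forms.
  \end{enumerate}
\end{theorem}

Here $\partial_y$ and $\partial_t$ are the total derivatives in the
independent variables $y$,~$t$. So the same space is a
finite-dimensional covering of \eqref{eq:main} and of a linear
equation, that is, a B\"acklund transformation between them.

\begin{proof}
  \emph{The covering.} Let $p_k$, $k\in I$, be a basis of the span of
  the canonical densities modulo $D\cA$. Adjoin variables $y_k$,
  $k\in I$, such that $D(y_k)$ and $\Ev_F(y_k)$ are the coefficients of
  $z^{-k}$ in $p$ and~$q_F$. Let $\cF'$ be the field of meromorphic
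  functions on this covering. Every other $p_k$ equals $D(y_k)$, where
  $y_k$ is a linear combination of the new variables plus an element
  of~$\cA$. Put $y=y_{-1}$ and
  \begin{equation*}
    \psi(z)=e^{zy}\exp\sum_{k\ge0}y_kz^{-k},
  \end{equation*}
  with $e^{zy}$ treated as a symbol. Then $D\psi=p\psi$ and
  $\Ev_F\psi=(q_F-\omega)\psi$ for some $\omega\in\Bbbk$ of degree~$n$.

  Extend $X$ by $Xy_k=(D+p)^{-1}Xp_k$, and $Y$ by~\eqref{eq:Y1}. Then
  \eqref{eq:X} persists for $G=F$, and we have
  $X(z_2)\log\psi(z_1)=\Gamma$ and $Yy_k=\Theta_k$. By the chain rule
  and Proposition~\ref{prop:dich}, $Yf$ is symmetric for all
  $f\in\cF'$ and has a pole at most along $z_1+z_2=0$. Its residue is
  $Zf$, where the vector field $Z$ is extended by $Zy_k=\Delta_k$. The
  degree of $Z$ in~$z$ is at most $\deg\phi+1$.

  \emph{Commutators.} The fields $\hat X=\psi X$ and
  $\hat Z=\psi(z)\psi(-z)Z$ commute with~$D$. Subtracting the two
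  expansions of $Yf$, we get
  \begin{equation*}
    [\hat X(z_2),\hat X(z_1)]=-e^{(z_1+z_2)y}\,\delta\,\hat Z(z_1),
    \qquad\delta=\sum_{j\in\ZZ}(-z_2/z_1)^j.
  \end{equation*}
  The value of $[\hat X(\xi),\hat Z(z)]$ on $u$ is proportional to the
  difference of the two expansions of~$\Delta$, which is zero. This
  field commutes with~$D$, so it kills~$\cA$. It also kills the~$y_k$,
  because $D+p(\xi)$ is injective. Hence it vanishes.

  Now make the fields tangent to the levels of~$y$:
  \begin{equation*}
    V=e^{-zy}(\hat X-\hat X(y)\partial_y)=\sum V_kz^k,\qquad
    W=\hat Z-\hat Z(y)\partial_y=\sum_{k\le k_0}W_kz^k.
  \end{equation*}
  On fields commuting with~$D$, the operation
  $B\mapsto B-B(y)\partial_y$ preserves commutators, and its results
  commute with~$\partial_y$. Therefore
  \begin{equation}\label{eq:heis}
    \begin{gathered}
      {}[V(z_2),V(z_1)]=-\delta\,W(z_1),\qquad[V_k,W_l]=0,\\
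      [V,\partial_y]=zV,\qquad[V,\partial_t]=\omega(z)V,\\
      [W,\partial_y]=0,\qquad[W,\partial_t]=(\omega(z)+\omega(-z))W.
    \end{gathered}
  \end{equation}

  \emph{Transitivity.} Let $\Omega$ be the $\cF'$-space of $1$-forms in
  $x$, $u_j$, $y_k$ modulo~$dy$. Each class has a unique representative
  \begin{equation*}
    \alpha=P\theta_0+\sum_{k\in I}c_k(dy_k-p_k\,dx),
  \end{equation*}
  where $P$ is a differential operator. Up to an invertible factor of
  degree zero, $\alpha(V)$ equals $\Phi(P+\sum c_kD^{-1}\ell_{p_k})$.
  The negative part of the operator here is
  $\sum c_kD^{-1}\circ\chi_k$, with $\chi_k=\delta p_k/\delta u$. It
  vanishes only if all $c_k$ do, since the Wronskian of the $\chi_k$,
  $k\in I$, is nonzero. So \emph{the map $\alpha\mapsto\alpha(V)$ is
  injective on~$\Omega$}. Moreover, $\deg\alpha(V)=\ord P$ if $\ord P$
  is large. Hence the forms with $\deg\alpha(V)\le d$ make up a
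  finite-dimensional space for each~$d$. The image of $\Omega$
  therefore has a basis whose elements have distinct degrees, bounded
  below by some~$d_0$.

  \emph{The fields $W_k$ span a finite-dimensional space over~$\cF'$.}
  For each $j>-d_0$, solving a triangular system gives a series
  $f=z^j+O(z^{-d_0})$ over $\cF'$ such that $[z^0]f(z)\alpha(V)=0$ for
  all~$\alpha$. This means that the vector field $[z^0]f(z)V(z)$ is
  zero. Let $f$ and $g$ be two such series. Multiply the first relation
  in~\eqref{eq:heis} by $f(z_1)g(z_2)$ and take the coefficient of
  $z_1^0z_2^0$. Both terms of the commutator give zero, so
  $[z^0]f(z)g(-z)W(z)=0$. The product $f(z)g(-z)$ can have any large
  degree~$j$. Thus $W_{-j}$ is a combination of
  $W_{1-j},\dots,W_{k_0}$ for all large~$j$, as required.

  \emph{The linear equation.} The annihilator $\Omega_0\subset\Omega$
  of all $W_k$ has finite codimension. By~\eqref{eq:heis}, it is
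  preserved by the Lie derivatives along $V_k$, $\partial_y$,
  and~$\partial_t$. By~\eqref{eq:heis} again, the space
  $U=\{\alpha(V)\mid\alpha\in\Omega_0\}\subset\cF'((z^{-1}))$ is
  preserved by $V_k$, $\partial_y+z$, and $\partial_t+\omega$. Let
  $e=\alpha(V)$ be the monic element of least degree in~$U$. The series
  $V_k(e)\in U$ have smaller degree and so vanish. By transitivity, the
  coefficients of $e$ depend on $y$ alone. Furthermore,
  $d\alpha(V_k,V_l)=-\alpha([V_k,V_l])=0$, and by transitivity
  $d\alpha\wedge dy=0$. Near a generic point we thus have
  $\alpha\equiv dv$ modulo~$dy$ for some function~$v$.

  The series $V(\partial_y^jv)=(\partial_y+z)^je$ are monic and have
  all degrees from $\deg e$ on. So they form a basis of~$U$, and the
  differentials of the $\partial_y^jv$ form a basis of~$\Omega_0$. This
  proves~(2). Finally, $V(\partial_tv)=\omega e\in U$ has degree
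  $\deg e+n$. Hence $\omega e=\sum_{j\le n}b_j(\partial_y+z)^je$, and
  comparison of coefficients shows that $b_j=b_j(y)$. The function
  $\partial_tv-\sum b_j\partial_y^jv$ is killed by~$V$, so it depends
  on $y$ alone. Adding a suitable function of $y$ to~$v$ makes it zero,
  which proves~(1).
\end{proof}

\begin{remark}
  By Theorem~\ref{thm:orders}, an equation of even order cannot be
  S-integrable. So every such equation with symmetries of arbitrarily
  high order is linearizable in the sense of Theorem~\ref{thm:lin}.
\end{remark}

\begin{remark}
  In the C-integrable case we assert no bound for the order at which
  the hierarchy starts, and in our generality there is none. The
  linearization of any symmetry of $u_t=u_n+xu$ solves~\eqref{eq:L}. So
  it commutes with $D^n+x$ and is a polynomial in this operator.
\end{remark}

\section{The Burgers and Korteweg-de Vries equations}
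\label{sec:ex}

\begin{example}
  For $u_t=u_2+2uu_1$ take $L=D+u+u_1D^{-1}$. Then
  \begin{equation*}
    p=z-u+D\log(z-u),\qquad\Gamma=-\frac1{z_1-u}-\frac1{z_2-u}.
  \end{equation*}
  The components of $\Gamma$ are Laurent polynomials, so $\phi=0$. The
  covering has one nonlocal variable $y_0$, with $D(y_0)=-u$, and
  $y=x$. One finds $V(y_0)=-e^{y_0}/z$. Hence $e=1/z$ and
  $v=e^{-y_0}$, which is the Cole--Hopf substitution $u=v_x/v$.
\end{example}

\begin{example}
  For $u_t=u_3+uu_1$ take $L^2=D^2+\frac23u+\frac13u_1D^{-1}$, so that
  $p=z-u/3z+O(z^{-3})$. By~\eqref{eq:Lambda}, the top component of
  $\Gamma$ is $-1/3z_1z_2$, and the first pole appears in degree~$-5$,
  with the polar part $u_1/9z_1^2z_2^2(z_1+z_2)$. Thus
  $\phi=-u_1/9z^5+\dotsb$. Here $h=2$ and $K_{2k+1}=2L^{2k}(u_1)$ for
  $k\ge0$, so that $\beta(z)\beta(-z)=-1/18z^4+\dotsb$. For $N=2$,
  formula~\eqref{eq:AN} takes the form
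  \begin{equation*}
    A_2=-18D^5+\dots+2u_1D^{-1}\circ u_1.
  \end{equation*}
  This agrees with the nonlocal operator
  $D^5+\dots-\frac19u_1D^{-1}\circ u_1$ computed in~\cite{KKV}.
\end{example}

\section*{Appendix: Proof of Proposition~\ref{prop:H}}

Put $\nabla_G=\Ev_G-[\ell_G,\,\cdot\,]$ and $[G,K]=\Ev_G(K)-\Ev_K(G)$.
Then
\begin{equation*}
  \ell_{[G,K]}=\Ev_G(\ell_K)-\Ev_K(\ell_G)-[\ell_G,\ell_K],\qquad
  [\nabla_G,\nabla_K]=\nabla_{[G,K]}.
\end{equation*}
Let $G$ be a symmetry. The operator $\nabla_F(\ell_G)=\Ev_G(\ell_F)$ has
order at most~$n$, whereas $\nabla_F(cL^j)$ has order $j+n-1$ for
nonconstant~$c$. Hence \eqref{eq:omega} holds for~$G$, with
$\omega_G=0$ if $\ord G\le1$. Further, $\nabla_G(L)$
solves~\eqref{eq:L}, so $\nabla_G(L)=g_G(L)$ with $g_G\in\Bbbk$, and
$G\in\cH$ if and only if $g_G=0$. For two symmetries the formulas above
give
\begin{equation}\label{eq:bracket}
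  g_{[G,K]}=g_Gg_K'-g_Kg_G',\qquad
  \omega_{[G,K]}=g_G\omega_K'-g_K\omega_G'+O(z).
\end{equation}
Taking $K=F$, we see that $\deg g_G\le2-n\le0$. If $G$ commutes with
symmetries of arbitrarily high order, then $g_G=0$
by~\eqref{eq:bracket}. This proves the proposition when the given
symmetries commute.

In the general case we use the known fact that, for $n\ge2$, the
time-independent symmetries of order at most~$1$ form a
finite-dimensional space (\cite{Sok}; see also~\cite{Mag}). It suffices
to show that the linear map $G\mapsto g_G$ has rank at most one.
Otherwise there are symmetries $G$ and $G_0$ such that $g_{G_0}\ne0$ and
$\deg g_{G_0}<\deg g_G$. Put $G_{j+1}=[G,G_j]$. By~\eqref{eq:bracket},
the series $g_{G_j}$ are nonzero and their degrees strictly decrease,
while
\begin{equation*}
  \ord G_{j+1}\le\max\bigl(\ord G_j-1,\ \ord G-1+\deg g_{G_j},\ 1\bigr).
\end{equation*}
So the $G_j$ are linearly independent and have order at most~$1$ for
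large~$j$, a contradiction.\qed

\end{document}
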